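# Soliton resolution for self-gravitating wave maps and Skyrme fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider spherically symmetric, asymptotically flat solutions of the Einstein equations coupled to a corotational Skyrme field or wave map with values in $\mathbb S^3$. The data may have any size and any degree. We prove that every solution which exists for all retarded time, that is, which forms no naked singularity, converges to a single static solution while its excess mass is radiated to infinity. The limit is flat space, a gravitating Skyrmion, or a nondegenerate black hole, possibly with Skyrme hair. In the last case an event horizon forms and the field converges up to the horizon. This carries the soliton resolution theorems for exterior wave maps and for the flat Skyrme model over to a setting in which the geometry is dynamical and the obstacle is created by the solution.

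## 1. Introduction

This paper determines the final states of maps $\mathcal U$ from a $(1+3)$-dimensional spacetime into $\mathbb S^3$ which generate their own gravitational field $\mathbf g$. The action is
$$\int\Big(\frac14R_{\mathbf g}-\frac\alpha2\operatorname{tr}P-\frac{\alpha\beta}4\big((\operatorname{tr}P)^2-\operatorname{tr}P^2\big)\Big)\,d\mathrm{vol}_{\mathbf g},\qquad P_{\mu\nu}=\langle\partial_\mu\mathcal U,\partial_\nu\mathcal U\rangle,$$
with $\alpha>0$ and $\beta\ge0$. The case $\beta=0$ is the Einstein–wave map system, and $\beta>0$ is the Einstein–Skyrme system. We assume corotational symmetry and use Bondi coordinates:
$$\mathcal U=(\omega\sin\psi,\cos\psi),\qquad \mathbf g=-S^2A\,du^2-2S\,du\,dr+r^2d\omega^2,\qquad A=1-\frac{2m}r .$$
Here $\omega\in\mathbb S^2$, the level sets of $u$ are outgoing light cones, and $\psi,m,S$ depend on $(u,r)$. Set
$$K(r,\psi)=\alpha(r^2+2\beta\sin^2\psi),\qquad V(r,\psi)=\alpha\Big(\sin^2\psi+\frac{\beta\sin^4\psi}{2r^2}\Big).$$
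The field equations reduce to
$$m_r=\tfrac12AK\psi_r^2+V,\qquad S_r=\tfrac1rSK\psi_r^2, \tag{1.1}$$
$$m_u=-S^{-1}K\psi_u^2+AK\psi_u\psi_r, \tag{1.2}$$
$$\nabla^a(K\nabla_a\psi)=\tfrac12K_\psi\nabla^a\psi\nabla_a\psi+V_\psi, \tag{1.3}$$
where $\nabla$ belongs to the $(u,r)$ part of the metric.

A *global solution of degree* $n\in\mathbb Z$ is a smooth solution of (1.1)–(1.3) on $\{u\ge0,\ r>0\}$ such that:

- $0\le m<r/2$, $S>0$, and $\psi(u,r)\to n\pi$ as $r\to0$;
- as $r\to\infty$, locally uniformly in $u$, we have $S\to1$, $\psi\to0$, $\partial_r(r\psi)=O(r^{-2})$ and $\partial_r^2(r\psi)=O(r^{-3})$.

The first condition holds when the center is regular and there are no anti-trapped spheres. The second is asymptotic flatness, and it makes $u$ the time of distant observers. Existence for all $u\geq 0$ therefore says that null infinity is complete, or that no naked singularity forms. It does not exclude black holes, whose event horizon lies at $u=\infty$. The Bondi mass and the radiation field,
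$$M(u)=\lim_{r\to\infty}m(u,r),\qquad W(u)=\sqrt\alpha\lim_{r\to\infty}r\psi(u,r),$$
satisfy $M'=-(W')^2$. In particular $M(u)$ decreases to a limit $M_\infty\geq 0$.

There are two kinds of regular static solutions $(Q,\bar m,\bar S)$ with $Q=O(r^{-2})$ and $\bar S\to1$ at infinity.

- A *soliton* has $A>0$ on $(0,\infty)$ and is analytic up to $r=0$, with $Q(0)\in\pi\mathbb Z$, $\bar m=O(r^3)$ and $\bar S(0)>0$. We then put $r_*=0$. Flat space is included.
- A *black hole* has $A>0$ on $(r_*,\infty)$ for some $r_*>0$ and is analytic up to $r_*$, with $A(r_*)=0<A'(r_*)$ and $\bar S(r_*)>0$. The Schwarzschild solutions are included.

For $\beta>0$, numerical work has produced several branches of both kinds, stable and unstable [16, 10, 2]. The black holes with Skyrme hair among them are classical counterexamples to the no-hair conjecture.

The soliton resolution conjecture predicts that large solutions relax to such equilibria by radiation. Bizoń, Chmaj and Maliborski [3] proposed wave maps outside a fixed ball as a test case. The conjecture was proved there by Kenig, Lawrie and Schlag [13], and in all equivariance classes by Kenig, Lawrie, Liu and Schlag [14], using the channels of energy of Duyckaerts, Kenig and Merle [11]. Rodriguez [18] treated a fixed wormhole. For the Skyrme model on Minkowski space, Li [15] proved global regularity and Jeong [12] recently proved soliton resolution. In all of these works the geometry is fixed and each degree has one static solution.

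With gravity, the closest result is Christodoulou's theorem [7] that a massless scalar field ends in flat space or in a Schwarzschild black hole; see [9] for decay rates. That field has no nontrivial static configurations. To our knowledge, no final state theorem for arbitrary large data was known for a self-gravitating field with solitons or hairy black holes. Our main result is the following.

**Theorem 1.1.** *Let $\alpha>0$, $\beta\geq0$, and let $(\psi,m,S)$ be a global solution of degree $n$. Then there is a soliton or a black hole $(Q,\bar m,\bar S)$, of total mass $M_\infty$, such that for every $r_1>r_*$,*
$$\sup_{r\ge r_1}\Big(|\psi-Q|+|\psi_r-Q'|+|m-\bar m|+|S-\bar S|+|\sqrt K\psi_u-W'(u)|\Big)+\int_{r_1}^\infty(\psi_r-Q')^2r^2dr\to0$$
*as $u\to\infty$. Moreover:*

1. *If $r_*=0$, then $\inf r=0$ along every ingoing light ray, and $m\to\bar m$ uniformly on $(0,\infty)$. If also $\beta>0$, then $Q(0)=n\pi$ and $\psi\to Q$ uniformly on $(0,\infty)$.*
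2. *If $r_*>0$, an event horizon forms. Precisely, let $\gamma_R$ be the ingoing light ray from $(u,r)=(0,R)$. For large $R$ it reaches $u=\infty$ with finite affine length, and*
$$\inf_{\gamma_R}r\to r_*,\qquad \sup_{\gamma_R}\big|\psi-Q(\max\{r,r_*\})\big|\to0\qquad\text{as }R\to\infty .$$
3. *If $\beta=0$, then $Q\equiv0$ and the limit is Minkowski or Schwarzschild.*

The convergence holds for all late times and to one limit, even though the static solutions have never been enumerated. The outgoing wave is the term $W'$, and it carries exactly the mass $M(0)-M_\infty$.

We do not address cosmic censorship, that is, the question of which data give global solutions; see [8] for a general criterion and [4] for self-similar singularities when $\beta=0$. We obtain no rate of convergence, and we make no claim about smooth extension across the horizon.

The proof follows the compactness and rigidity scheme of [11, 13, 14], carried out on light cones as in [6, 7]. Limits of time translates do not radiate. This determines their expansion at infinity and forces them to be static. Three further arguments are needed because of gravity, and each rests on $m\ge0$. We classify the static solutions that can appear (Section 2). We show that a solution which looks like a black hole from outside has a horizon (Section 4). Finally, we show that the solution cannot drift along a continuum of equilibria (Section 5.3).

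## 2. Preliminaries

Subscripts on $K$, $V$ and the function $\Theta$ below denote partial derivatives in $(r,\psi)$. All constants may depend on $\alpha$ and $\beta$.

### 2.1. Reduction to a semilinear equation

Put $B=SA$ and $D=\partial_u-\frac12B\partial_r$. The ingoing light rays, or *rays* for short, are the integral curves of $D$. By (1.1), $0<B\le S\le1$ and
$$(rB)_r=S(1-2V),\qquad B_r=\frac Sr(1-A-2V),\qquad (Sm)_r=S\big(\tfrac12K\psi_r^2+V\big). \tag{2.1}$$

Let $v$ be constant on rays and increasing in $r$. In the coordinates $(u,v)$ the metric is $-\Omega^2du\,dv+r^2d\omega^2$, with $r_u=-B/2$ and $\Omega^2=2Sr_v$. The field equations become
$$-4r_ur_v=A\Omega^2,\qquad (rr_v)_u=(rr_u)_v=-\tfrac14\Omega^2(1-2V), \tag{2.2}$$
$$\partial_u\frac{r_u}{\Omega^2}=-\frac{K\psi_u^2}{r\Omega^2},\qquad \partial_v\frac{r_v}{\Omega^2}=-\frac{K\psi_v^2}{r\Omega^2}, \tag{2.3}$$
$$2K\psi_{uv}+K_\psi\psi_u\psi_v+K_r(r_u\psi_v+r_v\psi_u)=-\tfrac12\Omega^2V_\psi .$$
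Differentiating the second equation of (2.3) in $u$ gives the remaining Einstein equation,
$$r(\log\Omega^2)_{uv}=-2r_{uv}-2\alpha r\psi_u\psi_v+\tfrac12\Omega^2V_r. \tag{2.4}$$

We remove the derivative terms by the substitution of Li [15] and Jeong [12]. Let
$$\Theta(r,\psi)=\int_0^\psi\sqrt{K(r,s)}\,ds,\qquad \Phi=\Theta(r,\psi).$$
The chain rule and (2.2) give
$$\Phi_{uv}=\tfrac14\Omega^2F,\qquad F=-\frac{V_\psi}{\sqrt K}-A\,\Theta_{rr}-\frac{1-A-2V}r\,\Theta_r. \tag{2.5}$$

We now return to Bondi coordinates, which are used everywhere except in Section 4. With $h=\partial_r\Phi$, equation (2.5) reads
$$2Dh=B_rh+SF. \tag{2.6}$$
For large $r$ and small $\psi$, Taylor expansion gives
$$F=-\frac\Phi{r^2}(2+\mathcal N),\qquad \mathcal N=\mathcal N\Big(\frac1r,\frac{\Phi^2}{r^2},\frac mr\Big), \tag{2.7}$$
where $\mathcal N$ is analytic near the origin and vanishes when its last two arguments do.

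For a global solution, $\Phi\to W$ as $r\to\infty$. Writing (2.6) as $2\partial_r\Phi_u=(Bh)_r+SF$ and integrating, we get
$$2\Phi_u=2W'+Bh-\int_r^\infty SF\,ds. \tag{2.8}$$
Since $\Phi_u=\sqrt K\psi_u$, letting $r\to\infty$ in (1.2) proves $M'=-(W')^2$. Hence $W'\in L^2(0,\infty)$.

The next lemma prevents the degree from escaping through the center.

**Lemma 2.1.** *Let $\beta>0$. If $(\psi,m)$ solves the first equation of (1.1) on $(0,\infty)$ and $0\le m<r/2$, then $\sin^4\psi\le6r^2/(\alpha\beta)$.*

*Proof.* Where $V\le1$ we have $\sin^4\psi\le2r^2/(\alpha\beta)$. Let $r$ lie in a component $(r_-,r_+)$ of $\{V>1\}$. Then $r_->0$, because $\int_0^rV\le r/2$. On this component
$$-\partial_r\sqrt A=\frac{AK\psi_r^2+2V+A-1}{2r\sqrt A}\ge\frac{\sqrt{KV}\,|\psi_r|}r\ge\frac{\alpha\beta}{4r^2}\,|\partial_r\sin^4\psi| .$$
Integrate from $r_-$ to $r$ and use $0<A\le1$. ∎

### 2.2. Static solutions

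For static solutions, (1.3) becomes
$$A\psi''+\frac{1-A-2V}r\psi'+A\frac{K_r}K\psi'+A\frac{K_\psi}{2K}\psi'^2=\frac{V_\psi}K. \tag{2.9}$$
This equation and the equation for $m$ form a closed system, and $S$ is found by integration. At the singular points we use a standard fact; compare [5], where it is applied in the same way to Yang–Mills fields.

**Lemma 2.2.** *Let $f(x,Y)$ be analytic. Suppose that $f(0,\cdot)$ vanishes on an analytic submanifold of codimension $k$, along which $\partial_Yf$ has $k$ negative eigenvalues. For each $Y_0$ in this submanifold, $x\,dY/dx=f(x,Y)$ has exactly one solution with $Y\to Y_0$ as $x\downarrow0$. It is analytic in $(x,Y_0)$ up to $x=0$.*

Indeed, this solution is the unstable curve of $(0,Y_0)$ for the system $(\dot x,\dot Y)=(x,f)$, whose manifold of equilibria is normally hyperbolic. The lemma applies in three places.

**At infinity.** Take $x=1/r$, $y=r^2\psi$ and $z=x\,dy/dx$. Then $x\,dz/dx=-3z+O(x)$ and $x\,dm/dx=O(x)$. So for each $(M,a)\in\mathbb R^2$ there is a static solution near infinity with
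$$m\to M,\qquad S\to1,\qquad \Phi=a/r+O(r^{-2}),$$
analytic in $(1/r,a)$.

**At a horizon.** Take $x=r-r_*$, $b=A/x$ and $p=\psi'$, and treat $r_*$ as an additional constant unknown. Then $x\psi'=xp$ and
$$xb'=\frac{1-2V}r-b+O(x),\qquad xp'=\frac1b\Big(\frac{V_\psi}K-\frac{1-2V}rp\Big)+O(x).$$
The nonzero eigenvalues are $-1,-1$. The local black hole solutions thus form an analytic family parametrized by $(r_*,\psi(r_*))$, subject to $V_*:=V(r_*,\psi(r_*))<\frac12$.

**At the center.** Take $x=r$, $q=(\psi-j\pi)/r$ with $j\in\mathbb Z$, $p=\psi'$ and $\mu=m/r^2$. Then
$$rq'=p-q,\qquad rp'=-2(p-q)\frac{1+\beta q(p+q)}{1+2\beta q^2}+O(r),\qquad r\mu'=-2\mu+O(r). \tag{2.10}$$
The nonzero eigenvalues are $-3,-2$. The local regular solutions thus form an analytic family parametrized by the slope $\psi'(0)$.

Continue the solution with parameters $(M,a)$ inward to the maximal interval $(r_*,\infty)$, $r_*\geq 0$, on which $A>0$. We call it *admissible* if $m\ge0$ on this interval. Let $\mathcal A_M$ be the set of $a$ for which this happens. By continuous dependence, $\mathcal A_M$ is closed.

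**Proposition 2.3.** *Every admissible solution is a soliton or a black hole. If $\beta=0$, it is Minkowski or Schwarzschild. The slopes $\psi'(0)$ of all solitons are bounded by a constant depending only on $\alpha$ and $\beta$.*

*Proof.* Introduce
$$N=S\sqrt A,\qquad \Pi=\sqrt KB\psi',\qquad Z=1-A-2V+AK\psi'^2,\qquad \Sigma=\int_{r_*}^rS,$$
the Komar mass $k=r^2\sqrt A\,N'=\frac12rSZ$, and the pendulum energy
$$E=\tfrac12AK\psi'^2+V(r,\tfrac\pi2)-V(r,\psi).$$
Note that $\Pi^2=N^2AK\psi'^2$. Differentiation gives
$$\Pi'=-\frac{K_r}{2K}\Pi+\frac{SV_\psi}{\sqrt K},\qquad k'=\alpha\beta S\Big(2A\psi'^2\sin^2\psi+\frac{\sin^4\psi}{r^2}\Big), \tag{2.11}$$
$$E'=-\frac Z{2r}K\psi'^2-\alpha rA\psi'^2-\frac{\alpha\beta(1-\sin^4\psi)}{r^3}. \tag{2.12}$$
Thus $0\le k'\le2Sm'$, and $k$ has a finite limit $k_*$ at $r_*$. At infinity, $k\to M$ and $E\to\alpha$.

**Case 1: $r_*>0$.** The function $m$ is monotone and bounded, so $A$ has a limit at $r_*$. By (2.11), $\Pi$ also has a limit. If the limit of $A$ were positive, then $S$ would be bounded below, $\psi'$ would be bounded, and the solution would extend. So $A$ and $N$ tend to $0$. This forces $k_*\ge0$, and hence $Z\geq 0$ everywhere.

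By (2.1), $N^2\le B\le C(r-r_*)$. Since $2m'\ge\Pi^2/N^2$ and $m'$ is integrable, we must have $\Pi(r_*)=0$. Therefore $|\Pi|\le C\Sigma$ near $r_*$.

Suppose first that $k_*>0$. From $(N^2)'=2Sk/r^2$ we get $N^2\ge c\Sigma$, so $AK\psi'^2\le C\Sigma\to0$. Thus $Z$ is bounded and $S=2k/(rZ)$ is bounded below. It follows that $B=N^2/S\ge c(r-r_*)$ and that $\psi'$ is bounded. So $\psi$ converges, and $1-2V_*=\lim Z>0$. By (2.1) and (2.11), $b$ and $p$ converge as well. Lemma 2.2 shows that the solution is a black hole.

Suppose next that $k_*=0$. Then $k\le2S\,(m-m(r_*))$, so $Z\to0$ and
$$AK\psi'^2=2V-1+o(1). \tag{2.13}$$
In particular $m'$ is bounded near $r_*$ and $k\le C\Sigma$. Integrating $(N^2)'\le C\Sigma\Sigma'$ gives $N\le C\Sigma$, and hence $\sqrt A\le C(r-r_*)$. The proper distance $\sigma=\int A^{-1/2}dr$ therefore tends to $-\infty$ at $r_*$. Writing a dot for $d/d\sigma$, we have
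$$\frac{d}{d\sigma}\sqrt A=\frac{Z-2K\dot\psi^2}{2r}.$$
So the integral of $\dot\psi^2$ over unit $\sigma$-intervals tends to zero, and so does the oscillation of $\psi$ on them. Now (2.13) gives $\dot\psi\to0$ and $2V\to1$.

By (2.12), $E\ge\alpha$. Consequently both $\sin\psi$ and $\cos\psi$ stay away from zero near $r_*$, and $V_\psi$ has one sign there, with $|V_\psi|\ge c$. Then (2.11) gives $|\Pi|\ge c\Sigma\ge c'N$. This contradicts $\dot\psi\to0$, so $k_*=0$ is impossible.

If $\beta=0$, then $k$ is constant and
$$M=k_*=\tfrac12r_*S(r_*)(1-2V_*)\le m(r_*)\le M.$$
So $m$ is constant and $\psi\equiv0$.

**Case 2: $r_*=0$.** Since $|Z|\le1+2m'$ and $m<r/2$, we have $k_*=0$. If $\beta=0$, this gives $M=0$, which is flat space.

Let $\beta>0$. By Lemma 2.1 there is $j\in\mathbb Z$ such that $\phi=\psi-j\pi$ satisfies $\phi^2\le Cr$ on an interval $(0,r_0]$, where $C$ and $r_0$ depend only on $\alpha,\beta$. If $\phi\equiv0$, the solution is flat. Otherwise (2.9) shows that $|\phi|$ has no positive local maximum there, and we may assume $\phi>0$ and $\phi'>0$.

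Let $y=r\phi'/\phi>0$ and $\theta=2\alpha\beta K^{-1}\sin^2\phi\in[0,1]$. Wherever $y\le1$, equation (2.9) gives
$$A\,ry'=(2-\theta-y)+A\big(2\theta y-(1+\theta)y^2\big)+2Vy+O(\phi^2).$$
The sum of the first two terms is affine in $A$. It equals $2-\theta-y$ at $A=0$ and $(1-y)(2-\theta+(1+\theta)y)$ at $A=1$. Hence $A\,ry'\ge1-y-C_1r$.

If $1-y>2C_1r$ at some point, then this inequality persists for smaller $r$, and there $ry'\ge\frac12(1-y)$. So $1-y$ is unbounded as $r\to0$, which contradicts $y>0$. Therefore $y\ge1-2C_1r$. Integrating, we find $\phi\le Cr$ on $(0,r_0]$ with $C=C(\alpha,\beta)$.

Now $V=O(r^2)$ and $\Pi'\le CS$. Also $\liminf_{r\to0}\Pi=0$, since otherwise $\phi'\ge c/r$. So $\Pi\le C\Sigma$, while $rB\ge\Sigma/2$ for small $r$ by (2.1). Thus $\phi'$ is bounded, $m=O(r^3)$ and $S(0)>0$. In (2.10), $p$ and $q$ are bounded and positive, and
$$r(p-q)'=-\lambda(r)(p-q)+O(r),\qquad\lambda\ge1.$$
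This forces $p-q=O(r)$, so $p$ and $q$ converge. Lemma 2.2 shows that the solution is a soliton. ∎

## 3. Exterior estimates and compactness

Set
$$X=|\Phi|+r|h|+r^2|h_r|,\qquad G=r^{-2}\partial_r(r^2h).$$
For the linearized equation on flat space, $G$ is constant along rays; this is the source of the Newman–Penrose constants [17].

**Lemma 3.1.** *For a global solution there are $R_0$ and $C$ such that, for all $u\ge0$ and $r\ge R_0$,*
$$B\ge\tfrac12,\qquad|\Phi|\le C,\qquad |\Phi-W|+r|h|+r^2|h_r|\le Cr^{-1/2}. \tag{3.1}$$
*The same holds for admissible static solutions, with $R_0$ and $C$ depending only on $M$.*

*Proof.* For $r\ge4M(0)$ we have $A\ge\frac12$, so $\int_r^\infty K\psi_r^2\le4M(0)$. For large $R_0$ and $r\geq R_0$ it follows that
$$\psi=O(r^{-1/2}),\quad |1-S|+|1-B|=O(r^{-1}),\quad B_r=O(r^{-2}),\quad F=O(r^{-3/2}).$$

Along a ray, $2D=-B\,d/dr$. Follow the ray through $(u,r)$ backward. It meets $\{u=0\}$ at a radius $r'\ge r$, where $h=O(r'^{-2})$ and $h_r=O(r'^{-3})$. Integrating (2.6) gives $h=O(r^{-1/2})$. Hence
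$$\psi_r=O(r^{-3/2}),\quad m_r=O(r^{-1}),\quad S_r=O(r^{-2}),\quad B_{rr}=O(r^{-3}).$$
Next,
$$2Dh_r=2B_rh_r+B_{rr}h+(SF)_r,$$
and the last two terms are $O(r^{-5/2})$. So $h_r=O(r^{-3/2})$ and $X\le Cr^{1/2}$.

Combining the equations for $h$ and $h_r$ with (2.7), we find that the terms of the flat linear equation cancel:
$$2DG=\mathcal E:=2B_rh_r+\Big(B_{rr}+\frac2rB_r\Big)h+\frac{2(B-S)}{r^2}h-\frac{2S_r}{r^2}\Phi-\frac{\partial_r(S\Phi\mathcal N)}{r^2}. \tag{3.2}$$
The preceding bounds show that
$$|\mathcal E|\le Cr^{-4}X. \tag{3.3}$$
Thus $G=O(r^{-5/2})$. Integrating $\partial_r(r^2h)=r^2G$ outward from $R_0$ gives $h=O(r^{-3/2})$, and (3.1) follows.

For a static solution, the backward rays go to $r=\infty$, where $h$, $h_r$ and $G$ vanish. The same proof applies. ∎

**Proposition 3.2.** *Let $(\psi,m,S)$ be a global solution and let $u_j\to\infty$. Along a subsequence, $(\Phi,h,h_r,m,S)(u_j+u,r)$ converges locally uniformly on $\mathbb R\times[R_0,\infty)$. The limit satisfies (1.1), (2.8) and (3.1), and it satisfies (3.2) and (3.3) along its rays. Its mass is $M_\infty$, and its radiation field $W$ is constant.*

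*Proof.* By (2.6) and (3.1), $h$ is uniformly Lipschitz. By (2.8), $\Phi_u=W'+O(1)$ with $W'\in L^2$. So a subsequence of $(\Phi,h)$ converges, and $W(u_j+\cdot)$ converges to a constant. The formulas
$$\log S=-\int_r^\infty K\psi_r^2\,\frac{ds}s,\qquad Sm=M(u)-\int_r^\infty S\big(\tfrac12K\psi_r^2+V\big)\,ds \tag{3.4}$$
and (3.1) give the convergence of $S$ and $m$. Hence $B$, $B_r$ and the rays converge.

Along rays, (3.2) is a linear equation for $G$ whose coefficients are continuous functions of $(r,\Phi,h,m,S)$. Moreover $G=O(r^{-5/2})$ uniformly at the far end of each ray. So $G$, and hence $h_r$, converges. We can now pass to the limit in the integrated forms of the equations. ∎

## 4. Estimates near a horizon

The time $u$ freezes at a horizon, so convergence on $r>r_*$ does not by itself show that a horizon is present. The next proposition rules out a solution which only imitates a black hole from outside.

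**Proposition 4.1.** *Let $(Q,\bar m,\bar S)$ be a black hole with horizon radius $r_*$. There is $C$ such that the following holds for all small $\varepsilon>0$. Let $(\psi,m,S)$ be a global solution or an admissible static solution. Suppose that on*
$$\Gamma=\{r=r_*+\varepsilon,\ u\ge u_0\}$$
*the quantities $(\psi,\psi_r,m,S)$ differ from $(Q,Q',\bar m,\bar S)$ by at most $\varepsilon^2$. Then every ray starting on $\Gamma$ is defined for all later $u$, has finite affine length, and satisfies*
$$|r-r_*|+|\psi-Q(r_*)|\le C\varepsilon^{1/4}. \tag{4.1}$$

*Proof.* We use the coordinates $(u,v)$ with $v=u$ on $\Gamma$. On $\Gamma$ we have
$$r_v=-r_u=B/2\simeq\varepsilon,\qquad\Omega^2=SB\simeq\varepsilon,\qquad\Phi_v=O(\varepsilon).$$

Fix $\eta>0$ so small that $r\ge r_*/2$ and $1-2V\ge c>0$ whenever the left side of (4.1) is at most $\eta$. Assume that this bound holds on a triangle $\{u_0\le v\le u\le L\}$. We prove (4.1) there with $C$ independent of $L$. A ray can end at finite $u$ only by reaching $r=0$, so the proposition then follows by continuity in $L$.

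**Step 1: first derivatives.** Since $r_u<0<r_v$, equation (2.2) gives
$$r_v+|r_u|\le C\varepsilon,\qquad\int_v^u\Omega^2(u',v)\,du'\le C\varepsilon. \tag{4.2}$$
The integral is the affine length of the ray. Also $|r_{uv}|+|\Phi_{uv}|\le C\Omega^2$ by (2.2) and (2.5). Hence $|\Phi_v|\le C\varepsilon$.

**Step 2: the redshift.** We claim that $\int_v^u\psi_u\psi_v\,du'=O(\varepsilon)$. Since $\psi_v=K^{-1/2}(\Phi_v-\Theta_rr_v)$, the integrand is a sum of two terms of the form $H_\psi(r,\psi)\psi_u\,p$, with $H$ smooth and $p\in\{\Phi_v,r_v\}$. Write $H_\psi\psi_u=\partial_uH-H_rr_u$ and integrate by parts. The claim follows from $p=O(\varepsilon)$, $p_u=O(\Omega^2)$, (4.2) and the monotonicity of $r$.

By (2.4), $\partial_v\log\Omega^2$ therefore changes by $O(\varepsilon)$ along each ray. To compute it on $\Gamma$, use $\Omega^2=2Sr_v$, $\partial_v\log S=O(\varepsilon)$ and $\partial_u\log r_v=-B_r/2$. With $\kappa=\frac12\bar B'(r_*)>0$, this gives
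$$\partial_v\log\Omega^2(u,v)=\kappa+\frac d{dv}\log B\big|_\Gamma(v)+O(\varepsilon).$$
Integrating from $v$ to $u$, we obtain
$$\Omega^2(u,v)=\varepsilon\exp\big(-\kappa(u-v)+O(1+\varepsilon(u-v))\big). \tag{4.3}$$

**Step 3: positivity of the mass.** For $\tau\in[1,2]$ and $u-v\ge\tau$, set
$$I(u,v)=\int_{u-\tau}^u(|\Phi_u|+|r_u|)(u',v)\,du',\qquad J(u,v)=\int_v^{v+\tau}(|\Phi_v|+r_v)(u,v')\,dv'.$$
By (2.3), $r_v/\Omega^2$ is positive and decreasing in $v$, and
$$\frac{r_v}{\Omega^2}(u,v)\ge c\int_v^{v+\tau}\frac{\psi_v^2}{\Omega^2}\,dv'.$$
Together with (4.3) and Cauchy–Schwarz, this gives $J\le Ce^{C\varepsilon(u-v)}r_v^{1/2}$. In the same way, $I\le Ce^{C\varepsilon(u-v)}|r_u|^{1/2}$.

The condition $m\ge0$ says exactly that $4|r_u|r_v\le\Omega^2$. Hence
$$I(u,v)J(u,v)\le C\varepsilon^{1/2}e^{-\kappa(u-v)/4}.$$
Now let $u_0\le v_0\le v$ and $u\le u_1\le L$. Since $|r_{uv}|+|\Phi_{uv}|\le C\Omega^2$, (4.3) shows that
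$$|I(u,v_0)-I(u,v)|+|J(u_1,v)-J(u,v)|\le C\varepsilon e^{-\kappa(u-v)/2}.$$
We conclude that
$$I(u,v_0)\,J(u_1,v)\le C\varepsilon^{1/2}e^{-\kappa(u-v)/4}. \tag{4.4}$$

**Step 4: proof of (4.1).** Fix a point $(u_1,v_0)$ of the triangle. If $u_1-v_0\le1$, then (4.1) follows from Step 1. Otherwise divide $[v_0,u_1]$ into intervals of equal length $\tau\in[1,2]$. For a division point $t$, put
$$\Delta_1(t)=\int_{v_0}^t(|\Phi_v|+r_v)(u_1,v)\,dv,\qquad \Delta_2(t)=\int_t^{u_1}(|\Phi_u|+|r_u|)(u,v_0)\,du.$$
Summing (4.4) gives $\Delta_1(t)\Delta_2(t)\le C\varepsilon^{1/2}$. By Step 1, $\Delta_1$ grows by $O(\varepsilon)$ on each interval. Let $t$ be the first division point with $\Delta_1(t)\ge\varepsilon^{1/4}$, or let $t=u_1$ if there is none. In both cases $\Delta_1(t)+\Delta_2(t)\le C\varepsilon^{1/4}$.

By (4.3), the integral of $\Omega^2$ over $[t,u_1]\times[v_0,t]$ is $O(\varepsilon)$. Integrating $f_{uv}$ over this rectangle, for $f=r$ and for $f=\Phi$, we get
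$$|f(u_1,v_0)-f(t,t)|\le\Delta_1(t)+\Delta_2(t)+C\varepsilon\le C\varepsilon^{1/4}.$$
Since $(t,t)\in\Gamma$, this proves (4.1). ∎

## 5. Rigidity argument

We first show that every limit in Proposition 3.2 is static. We then show that the limit does not depend on the sequence.

### 5.1. Step I: asymptotics at infinity

**Lemma 5.1.** *For a limit as in Proposition 3.2 there is a constant $a$ such that, uniformly in $u\in\mathbb R$,*
$$|\Phi-ar^{-1}|+r|h+ar^{-2}|+r^2|h_r-2ar^{-3}|\le Cr^{-2}. \tag{5.1}$$
*Moreover, $\mathcal A_M$ is compact for each $M\ge0$.*

*Proof.* Since $W$ is constant, (2.7), (2.8) and (3.1) give
$$\Phi_u=W/r+O(r^{-3/2}).$$
For fixed $r$, the function $\Phi$ is bounded on $\mathbb R$. So $|W|\le Cr^{-1/2}$ for every $r\geq R_0$, that is, $W=0$. Then (3.1) gives $X\le Cr^{-1/2}$.

Backward rays now tend to $r=\infty$, where $G\to0$. By (3.2) and (3.3), a bound $X\le Cr^{-p}$ with $p\geq0$ implies $|G|\le Cr^{-3-p}$. Taking $p=\frac12$ shows that $r^2h$ tends to a bounded function $-a(u)$, and that $X\le C/r$. Taking $p=1$ then gives (5.1) with $a=a(u)$.

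Insert this expansion in (2.8). The terms of order $r^{-2}$ cancel, so $\Phi_u=O(r^{-3})$. Hence
$$|a(u')-a(u)|\le Cr^{-1}+C|u'-u|r^{-2}$$
for all large $r$, and $a$ is constant.

The bound on $a$ obtained here depends only on $M$ and the constants in (3.1). The same argument applies to admissible static solutions. So the closed set $\mathcal A_M$ is bounded. ∎

### 5.2. Step II: the limits are static

**Proposition 5.2.** *Let $(\psi,m,S)$ be a global solution and let $u_j\to\infty$. There are a subsequence and $a\in\mathcal A_{M_\infty}$ such that $(\psi,\psi_r,m,S)(u_j+u,r)$ converges to the static solution with parameters $(M_\infty,a)$, locally uniformly on $\mathbb R\times(r_*,\infty)$.*

*Proof.* Take a limit from Proposition 3.2, and let $a$ be given by Lemma 5.1. Let bars denote the static solution with parameters $(M_\infty,a)$, and let $\delta$ denote the limit minus this static solution. Both satisfy (5.1), so for large $R$
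$$Y(R)=\sup_{u\in\mathbb R,\ r\ge R}r^2\big(|\delta\Phi|+r|\delta h|+r^2|\delta h_r|\big)<\infty.$$
The two solutions have the same mass, so (3.4) gives $|\delta m|+|\delta S|\le CY(R)r^{-4}$ for $r\ge R$.

After (1.1) and (2.1) are substituted, $r^4\mathcal E$ is a smooth function of $(1/r,\Phi,rh,r^2h_r,m,S)$, and these arguments are bounded. Also $\bar G_r=O(r^{-5})$. Along the rays of the limit we therefore have
$$2D\,\delta G=\delta\mathcal E+\delta B\,\bar G_r=O\big(Y(R)r^{-6}\big).$$
So $|\delta G|\le CY(R)r^{-5}$. Integrating twice in $r$ from infinity gives $Y(R)\le CR^{-1}Y(R)$. Hence the limit is static on $r\ge R$ once $R$ is large.

It remains to propagate the convergence inward. Fix $r_1\in(r_*,R)$ and $T>0$, and let $\Lambda=4/\min_{[r_1,R]}\bar B$. Now let $\delta$ denote the $j$-th translate minus the static solution, and set
$$e_j(r)=\sup\big\{(|\delta\Phi|+|\delta h|+|\delta m|+|\delta S|)(u,r):\ -T+\Lambda(R-r)\le u\le T\big\}.$$
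The functions $\Phi,m,S$ obey differential equations in $r$ whose right sides are smooth in $(r,\Phi,h,m,S)$. In addition,
$$2D\,\delta h=\delta(B_rh+SF)+\delta B\,\bar h_r .$$
As long as $e_j$ is small on $[r,R]$, we have $2/B\le\Lambda$, so backward rays stay in the region that defines $e_j$. Thus
$$e_j(r)\le Ce_j(R)+C\int_r^Re_j(s)\,ds.$$
Since $e_j(R)\to0$, Gronwall's inequality and a continuity argument give $e_j\to0$ uniformly on $[r_1,R]$. Finally, $m\ge0$ passes to the limit, so the static solution is admissible. ∎

### 5.3. Step III: nonexistence of a continuum of final states

**Proposition 5.3.** *For each $M\ge0$, the set $\mathcal A_M$ contains no interval of positive length.*

*Proof.* If $\beta=0$, then $\mathcal A_M=\{0\}$ by Proposition 2.3. Let $\beta>0$. Call $a\in\mathcal A_M$ a *black hole point* or a *soliton point* according to the type of the solution.

*Black hole points.* Let $a_0$ be one, with horizon radius $r_*$. Proposition 4.1 applies to all admissible $a$ near $a_0$. In a static solution the rays approach the inner endpoint of the maximal interval. So these $a$ are black hole points, and their parameters $(r_*,\psi(r_*))$ tend to those of $a_0$ as $a\to a_0$. In particular, the black hole points are relatively open in $\mathcal A_M$.

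Fix $r_2$ slightly larger than $r_*$. On the analytic family of local black hole solutions, the map $(r_*,\psi(r_*))\mapsto(m,\psi)(r_2)$ is a local diffeomorphism, because at $r_2=r_*$ its Jacobian determinant is $\frac12-V_*>0$. This family is therefore described by one analytic equation for $(\psi,\psi',m)(r_2)$. Hence, near $a_0$, the set $\mathcal A_M$ is the zero set of an analytic function of $a$.

*Soliton points.* Let $a_0$ be one. By Proposition 2.3, all soliton slopes lie in a fixed compact interval. For small $r_2$, the map $\psi'(0)\mapsto\psi(r_2)$ has positive derivative on a neighborhood of that interval. So the corresponding data $(\psi,\psi',m)(r_2)$ form embedded analytic arcs, one for each value of $\psi(0)$. Hence the soliton points near $a_0$ are the common zeros of two analytic functions of $a$.

*The first law.* Suppose that an open interval consists of black hole points. Along it, $r_*$ is analytic in $a$. Differentiating the equation for $m$ in $a$ and using (2.9) gives the first law of black hole mechanics (cf. [19]) in the form
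$$\partial_r\big(S\,\partial_am-KB\psi'\,\partial_a\psi\big)=0.$$
The expression in parentheses tends to $0$ at infinity, since $M$ is fixed. At the horizon it equals $S(r_*)(\frac12-V_*)\,\partial_ar_*$. So $r_*$ is constant on the interval.

*Conclusion.* Suppose that $\mathcal A_M$ contains an open interval. If this interval contains a black hole point, take the maximal open interval of black hole points around it. By compactness, it has an endpoint $a_1\in\mathcal A_M$. If $a_1$ were a soliton point, continuous dependence would give $r_*\to0$ as $a\to a_1$, whereas $r_*$ is a positive constant. So $a_1$ is a black hole point. The analytic function which defines $\mathcal A_M$ near $a_1$ vanishes on one side of $a_1$, hence on both. This contradicts maximality.

Otherwise, take a maximal open interval of soliton points. Its endpoints lie in $\mathcal A_M$, and they are soliton points because the black hole points are relatively open. Analyticity gives the same contradiction. ∎

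### 5.4. Proof of Theorem 1.1

Fix $R>\max\{R_0,2M_\infty\}$. The curve $u\mapsto(\psi,\psi_r,m)(u,R)$ is continuous and bounded, so its limit set as $u\to\infty$ is nonempty and connected. By Proposition 5.2, this set lies in the image of the compact set $\mathcal A_{M_\infty}$ under a continuous injective map. By Proposition 5.3, it is a single point.

Thus all subsequential limits are the same admissible solution $(Q,\bar m,\bar S)$, and $(\psi,\psi_r,m,S)$ converges to it locally uniformly on $r>r_*$. By Proposition 2.3, it is a soliton or a black hole, and assertion 3 holds.

By (3.1), we have $\psi=O(r^{-1})$, $\psi_r=O(r^{-2})$ and $F=O(r^{-2})$ uniformly in $u$. Together with (3.4), these bounds give uniform convergence on $[r_1,\infty)$ and convergence of the integral in the theorem. By (2.8), $\sqrt K\psi_u-W'$ converges uniformly to its value for the static solution, which is zero.

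For each $r_1>r_*$, the function $B$ is bounded below on $r\ge r_1$ at late times. So every ray eventually enters $\{r\le r_1\}$.

If $r_*=0$, this shows that $\inf r=0$ on every ray. The bound $0\le m<r/2$ makes the convergence of $m$ uniform down to $r=0$. If $\beta>0$, Lemma 2.1 gives $|\psi(u,r)-n\pi|\le C\sqrt r$ for small $r$, uniformly in $u$. This proves assertion 1.

If $r_*>0$, then for every small $\varepsilon$ the hypothesis of Proposition 4.1 holds with some $u_0$. Since $B\le1$, the ray $\gamma_R$ reaches $r=r_*+\varepsilon$ after time $u_0$ when $R$ is large. From then on it satisfies (4.1), and it has finite affine length. On the earlier part of $\gamma_R$, either $u$ is large and $\psi$ is close to $Q$, or $r$ is large and both are small. Letting $R\to\infty$ and then $\varepsilon\to0$ proves assertion 2. ∎
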